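\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Dsg}{D_{\mathrm{sg}}}
\newcommand{\Hom}{\operatorname{Hom}}
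\newcommand{\End}{\operatorname{End}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\QCoh}{\operatorname{QCoh}}
\newcommand{\Free}{\operatorname{Free}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\id}{\operatorname{id}}
\DeclareMathOperator*{\colim}{colim}

\title[Finite determinacy of singularity categories]
{Mac Lane cohomology and finite determinacy of singularity categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the singularity category of a scheme is determined by a finite
infinitesimal neighbourhood of the singular locus, together with the normal cone.
The singular locus is arbitrary. The theorem applies to varieties over perfect fields
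and to arithmetic schemes, and the two schemes being compared may have different
characteristics. This sharpens Orlov's theorem on formal neighbourhoods, although the
formal neighbourhood itself is not finitely determined.

In mixed characteristic the equivalence is one of stable $\infty$-categories, and we show
that it need not exist for DG categories. The part of the Jacobian ring is played by
Mac Lane cohomology of the second kind, for which we extend Efimov's vanishing at
non-critical primes to all dimensions.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

This paper determines how much of a scheme is needed to reconstruct its singularity
category, and explains the role of Mac Lane cohomology in this question.

The model for our result is classical. Let $w$ be a complex polynomial with an isolated
critical point. Near that point its Jacobian ring, which is the Hochschild cohomology of
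the second kind of $(\C[x_1,\dots,x_n],w),$ is finite-dimensional. It follows that $w$ is
\emph{finitely determined}: a function with the same Taylor expansion to a high enough
order differs from $w$ by a formal change of coordinates \cite{To}. There are similar
theorems for other isolated singularities over a field \cite{Ar}, \cite{El}, \cite{CS}.

Efimov \cite{Ef} introduced a version of the Jacobian ring over the sphere spectrum,
the Mac Lane cohomology of the second kind $HML^{II,\bullet}(R,w).$ For a number ring he
found that it detects the primes $\rho$ with $w^{|k(\rho)|}\equiv w \bmod \rho^2;$ for
$R=\Z$ these are essentially the Wieferich primes to the base $w.$ So this invariant
sees a derivative ``in the direction of $p$'', which no derivation provides. One may ask
which determinacy theorem goes with it. Such a theorem cannot be about the schemes
themselves, for two reasons.

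\smallskip

$\bullet$ A jet does not know the characteristic. The rings $\F_p[[x,y]]/(xy)$ and
$\Z_p[[x,y]]/(xy,\,p-x^N-y^N)$ agree modulo the $N$-th power of the maximal ideal.

$\bullet$ If the singular locus is a projective variety of positive dimension, its formal
neighbourhood need not be finitely determined, even over $\C$ (Example \ref{ex:formal}).

\smallskip

Both difficulties disappear when one passes to categories. For a noetherian scheme $X,$
let $\Dsg(X)$ be the idempotent completion of $D^b_{coh}(X)/\Perf(X),$ regarded as a
stable $\infty$-category. By a theorem of Orlov \cite{Or}, it depends only on the
\emph{formal} neighbourhood of the singular locus.

\begin{defi}\label{defi:close}
Let $Y\subset X$ and $Y'\subset X'$ be closed subschemes of noetherian schemes, with ideal
sheaves $\cI$ and $\cI',$ and let $N\geq 2.$ The pairs $(X,Y)$ and $(X',Y')$ are
$N$-close if there is an isomorphism $V(\cI^N)\cong V(\cI'^N)$ taking $Y$ to $Y',$ such
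that the induced isomorphism $\cI/\cI^2\cong\cI'/\cI'^2$ extends to an isomorphism of
graded algebras $\gr_{\cI}\cO_X\cong\gr_{\cI'}\cO_{X'}.$
\end{defi}

The last condition says that the normal cones agree. Something of this kind is needed to
exclude $X'=V(\cI^N).$ It is automatic when both embeddings are regular.
The following is the main theorem of the paper.

\begin{theo}\label{th:main}
Let $X$ be a separated scheme of finite type over $\Z,$ or over a complete noetherian
local ring with perfect residue field. Let $Y\subset X$ be a closed subscheme such that
$X\setminus Y$ is regular. Then there is an integer $N$ with the following property.

Suppose that $(X',Y')$ is $N$-close to $(X,Y),$ and that all closed singular points of
$X'$ lie in $Y'.$ Then $X'\setminus Y'$ is regular, and
$$\Dsg(X')\simeq\Dsg(X).$$

If $X$ is of finite type over a perfect field $k,$ and $X'$ and the isomorphism of
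Definition \ref{defi:close} are defined over $k,$ then for a suitable $N$ the equivalence
can be chosen $k$-linear, that is, as an equivalence of DG categories.
\end{theo}

Since the equivalence is one of $\infty$-categories, it identifies all localizing
invariants. For instance, the cofibre of the map $K(X)\to G(X)$ is finitely determined.
Taking for $Y$ the special fibre of a family, we get the following statement.

\begin{cor}\label{cor:dvr}
Let $\cO$ be a complete discrete valuation ring with perfect residue field and uniformizer
$\pi.$ Let $X$ be a proper flat $\cO$-scheme with regular generic fibre. There is an $N$
such that $\Dsg(X')\simeq\Dsg(X)$ whenever $X'$ is proper and flat over a discrete
valuation ring $\cO'$ with uniformizer $\pi',$ and there is an isomorphism
$X/\pi^N\cong X'/\pi'^N$ taking $\pi$ to $\pi'.$
\end{cor}

Here $\cO$ and $\cO'$ may have different characteristics, as in Deligne's theory of close
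local fields \cite{De}. Section \ref{sec:applications} contains further consequences. In
particular, the singularity category of a hypersurface does not determine even the
characteristic of the ring, whereas over $\C$ the DG singularity category and the
dimension determine a complete isolated hypersurface singularity \cite{HK}.

In mixed characteristic it is essential to work over the sphere spectrum.

\begin{theo}\label{th:not_dg}
The singularity categories of the rings $\Z_p[[z]]/(pz-z^{n+1}),$ $n\geq1,$ are pairwise
inequivalent as DG categories over $\Z.$ For large $n$ they are all equivalent as stable
$\infty$-categories.
\end{theo}

The proof of Theorem \ref{th:main} starts from an absolute version of the fact that the
Jacobian ideal annihilates the singularity category. Write $Z(\cC)$ for the spectrum of
endomorphisms of the identity functor of $\cC,$ that is, for its topological Hochschild
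cohomology.

\begin{theo}\label{th:nilpotence_intro}
Let $R$ be a finitely generated algebra over $\Z,$ or over a complete noetherian local ring
with perfect residue field. If $t\in R$ and $R[1/t]$ is regular, then $t$ is nilpotent in
$\pi_0Z(\Dsg(R)).$
\end{theo}

This is where Mac Lane cohomology of the second kind enters. The rest of the argument is
categorical. If functions $t_i$ are nilpotent in the centre of a category, then the tower
of its reductions modulo the powers of the $t_i$ is pro-isomorphic to the category itself.
Each of these reductions can be read off from a finite thickening, and a form of
Nakayama's lemma finishes the proof.

Several ideas have earlier sources. Over a field, annihilation of cohomology by the
Jacobian ideal is well known, see \cite{IT}. Jacobian criteria with a derivative in the
direction of $p$ are due to Hochster and Jeffries \cite{HJ} and to Saito \cite{Sa}.
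Recovering an object from a truncation, once its cohomology is annihilated, goes back to
Maranda \cite{Mar}. Our obstruction argument uses Lurie's cell structure on a polynomial
ring \cite{Rot}, and a vanishing line in the manner of Burklund \cite{Bu}. DG algebras that
become equivalent only over the sphere were discovered by Dugger and Shipley \cite{DS}.
We do not give an explicit value of $N,$ and we prove nothing about the distribution of
Wieferich primes.

Here is the plan of the paper.

Section \ref{sec:prelim} fixes the notation and recalls what we need about linear
categories and singularity categories.

In Section \ref{sec:HML} we prove that the cohomology operators of a complete intersection
are nilpotent in Mac Lane cohomology over the regular locus (Proposition
\ref{prop:operators}), and deduce Theorem \ref{th:nilpotence_intro}.

Section \ref{sec:nilpotent} treats an arbitrary category with a nilpotent action of a
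polynomial ring. Its results are the pro-isomorphism above (Corollary \ref{cor:pro}) and a
criterion for a functor to be an equivalence (Proposition \ref{prop:recognition}).

In Section \ref{sec:thickenings} we show that the reductions of a singularity category
depend only on finite jets.

Theorem \ref{th:main} is proved in Section \ref{sec:proof}, and Section
\ref{sec:applications} contains the applications and examples.

\section{Preliminaries on linear categories}
\label{sec:prelim}

Throughout, $\kk$ is either the sphere spectrum $\bS$ or a perfect field $k.$ The second
choice is needed only for the last assertion of Theorem \ref{th:main}. Tensor products are
derived, and unadorned ones are taken over $\kk.$

By a \emph{category} we mean a small idempotent complete stable $\kk$-linear
$\infty$-category. Functors are exact and $\kk$-linear, and quotients are idempotent
completed. ``Generated'' means generated as a thick subcategory. We write $\Hom$ for
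mapping spectra and $\Map$ for mapping spaces.

The centre $Z(\cC)=\End(\id_{\cC})$ of a category is an $E_2$-algebra over $\kk.$ For an
$E_\infty$-algebra $A,$ an $A$-linear structure on $\cC$ is the same as an $E_2$-map
$A\to Z(\cC),$ see \cite[Section 4.8.5]{HA}. It allows us to tensor objects of $\cC$ with
perfect $A$-modules. If $B$ is an $E_\infty$-algebra over $A$ which is perfect as a module,
then $\cC\otimes_AB$ is generated by the image of $\cC,$ and
\begin{equation}\label{eq:hom}
\Hom_{\cC\otimes_AB}(C,C')\simeq\Hom_{\cC}(C,C'\otimes_AB),\qquad C,C'\in\cC.
\end{equation}

Let $\Lambda=\kk[t_1,\dots,t_d]$ be the monoid algebra of $\N^d.$ For $m\geq1$ put
$$\Lambda_m=\Lambda\otimes_{\kk[t_1^m,\dots,t_d^m]}\kk,\qquad J_m=\fib(\Lambda\to\Lambda_m).$$
As a $\Lambda$-module, $\Lambda_m$ is the Koszul complex of $t_1^m,\dots,t_d^m,$ so it is
perfect. We have $\Lambda_1=\kk.$ For a $\Lambda$-linear category $\cC$ we put
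$\cC_m=\cC\otimes_\Lambda\Lambda_m.$ These categories form a tower under $\cC,$ whose
transition functors are denoted by $q_{n,m}:\cC_n\to\cC_m.$

\begin{lemma}\label{lem:weights}
1) For $n>m,$ the map $J_n\otimes_\Lambda\Lambda_1\to J_m\otimes_\Lambda\Lambda_1$ is null.

2) The map of $E_\infty$-algebras
$\Lambda_1\otimes_\Lambda\Lambda_{m+1}\to\Lambda_1\otimes_\Lambda\Lambda_m$ factors through
$\kk.$

3) The diagram of $\Lambda$-algebras
$\Lambda_1\to\Lambda_1\otimes_\Lambda\Lambda_m\leftarrow\Lambda_m$ comes from a diagram of
$\Lambda_{m+1}$-algebras.
\end{lemma}

\begin{proof}
All these objects are $\N^d$-graded. The algebra $\Lambda_m$ has weights in $[0,m-1]^d.$
The algebra $\Lambda_1\otimes_\Lambda\Lambda_m$ has weights in $\{0,m\}^d,$ and its part of
weight zero is $\kk.$ Hence $J_m\otimes_\Lambda\Lambda_1$ has weights in
$\{0,m\}^d\setminus\{0\}.$ So the two modules in 1) have no weight in common.

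Discarding the weights outside $[0,m]^d$ is a symmetric monoidal localization. It takes
$\Lambda_1\otimes_\Lambda\Lambda_{m+1}$ to $\kk$ and $\Lambda$ to $\Lambda_{m+1},$ and it
does not change the three algebras in 3). This gives 2) and 3).
\end{proof}

For a closed subscheme $Y$ of a noetherian scheme $X,$ put
$\Dsg(X,Y)=D^b_{coh,Y}(X)/\Perf_Y(X),$ where the subscript indicates support in $Y.$ If
$X=\Spec R$ and $Y$ is defined by $t=(t_1,\dots,t_d),$ we write $\Dsg(R,t).$ The next
proposition is essentially contained in \cite[Section 2]{Or}.

\begin{prop}\label{prop:orlov}
1) $\Dsg(X,Y)$ is a full subcategory of $\Dsg(X).$ They coincide if $X\setminus Y$ is
regular.

2) $\Dsg(X,Y)$ depends only on the formal completion of $X$ along $Y.$ If this completion
is $\Spf R,$ with ideal of definition $(t),$ then $\Dsg(X,Y)\simeq\Dsg(R,t).$

3) Let $\{U_\alpha\}$ be a finite open cover of $X,$ and $U_I$ the intersection
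corresponding to a non-empty set $I$ of indices. Then
$\Ind\Dsg(X,Y)\simeq\lim_I\Ind\Dsg(U_I,Y\cap U_I).$
\end{prop}

\begin{proof}
By \cite{TT}, a map from a perfect complex to an object of $D^b_{coh,Y}(X)$ factors through
$\Perf_Y(X).$ So the functor in 1) is fully faithful. By the localization theorems for
$D^b_{coh}$ and $\Perf,$ the quotient is $\Dsg(X\setminus Y).$

For 2), recall that $D^b_{coh,Y}(X)$ is the bounded derived category of coherent sheaves
supported on $Y,$ and that perfectness can be tested on completed stalks.

By the same localization theorems, restriction to an open subset $U$ is base change along
$\QCoh(X)\to\QCoh(U).$ So 3) follows from Zariski descent for modules over $\QCoh(X).$
\end{proof}

\section{Mac Lane cohomology and the centre of a singularity category}
\label{sec:HML}

If $\kk=\bS,$ let $P$ be either a polynomial ring over $\Z,$ or a polynomial ring over
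$V[[x_1,\dots,x_n]],$ where $V$ is a field of characteristic zero or the ring of Witt
vectors of a perfect field of positive characteristic. By Cohen's structure theorem, every
ring in Theorem \ref{th:nilpotence_intro} is a quotient of such a $P.$ If $\kk=k,$ let $P$
be a polynomial ring over $k.$ In all cases $P$ is regular, excellent and of finite
dimension.

For an animated (that is, simplicial) commutative ring $A$ and an $A$-module $M,$ put
$$T(A)=A\otimes_{A\otimes A}A,\qquad
H^i(A,M)=\pi_{-i}\Hom_{A\otimes A}(A,M)=\pi_{-i}\Hom_A(T(A),M).$$
For $\kk=\bS$ this is Mac Lane cohomology (see \cite{PW}), and for $\kk=k$ it is Hochschild
cohomology. The ring $H^\bullet(A)=H^\bullet(A,A)$ is graded commutative. Let $L_A$ be the
cotangent complex of $A$ over $\pi_0\kk.$ The natural map $T(A)\to L_A[1]$ gives a map
\begin{equation}\label{eq:cotangent}
\pi_0\Hom_A(L_A,M[1])\to H^2(A,M).
\end{equation}

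\subsection{Cohomology operators}
Let $f_1,\dots,f_c\in P,$ and let $A$ be the derived quotient of $P$ by these elements,
that is, their Koszul algebra. The $c$ components of the map $L_A\to L_{A/P}=A^c[1]$ give
classes
$$y_1,\dots,y_c\in H^2(A).$$
They are the cohomology operators of Gulliksen \cite{Gu}. As maps of bimodules $A\to A[2]$
they are linear over $A\otimes_PA,$ and
\begin{equation}\label{eq:koszul}
\fib(y_1)\otimes_A\dots\otimes_A\fib(y_c)\simeq A\otimes_PA.
\end{equation}
Indeed, by base change it suffices to see this for the ring $\Z[\tau]$ and the element
$\tau.$ There $A\otimes_PA$ is an exterior algebra on a class of degree one, and $y$ is the
boundary map of the triangle $A[1]\to A\otimes_PA\to A.$

\begin{prop}\label{prop:operators}
Let $g\in P.$ Suppose that $f_1,\dots,f_c$ is part of a regular system of parameters of
$P_\fq$ for every prime $\fq$ that contains the $f_j$ and does not contain $g.$ Then each
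$gy_j$ is nilpotent in $H^\bullet(A).$
\end{prop}

\begin{proof}
Let $U$ be the set of these primes $\fq.$

{\it Step 1: ordinary derivatives.} The composition
$L_A\to A^c[1]\to(L_P\otimes_PA)[1]$ is null. Hence $\sum_jD(f_j)y_j=0$ for every
derivation $D$ of $P$ over $\pi_0\kk.$ By Cramer's rule, the ideal $\mathfrak j$ of
$c\times c$ minors of the Jacobian matrix of the $f_j$ kills every $y_j.$

If $\kk=k,$ no prime in $U$ contains $\mathfrak j,$ and we are done. Let $\kk=\bS.$ By the
Jacobian criterion in characteristic zero \cite[\S30]{Mat}, no prime in $U$ of residue
characteristic zero contains $\mathfrak j.$ So $\nu g^e\in\mathfrak j+(f_1,\dots,f_c)$ for
some positive integers $\nu$ and $e,$ and therefore $\nu g^ey_j=0.$ It remains to show, for
each prime number $p,$ that some power of $gy_j$ is divisible by $p.$ For then some power
is divisible by $\nu,$ and a higher power vanishes.

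{\it Step 2: residue fields.} Let $\fq\in U$ contain $p,$ and let $\kappa$ be its residue
field. We claim that $y_j^p=0$ in the ring $H^\bullet(A,\kappa).$ This ring embeds into
$H^\bullet(A,\kappa'),$ where $\kappa'$ is the perfection of $\kappa.$

Since $A_\fq$ is a regular local ring, $L_{\kappa/A}$ is concentrated in homological degree
$1.$ The complex $L_{\kappa'/\kappa}$ is concentrated in degrees $0$ and $1.$ Hence
$H_2(L_{\kappa'/A})=0,$ and the map
$$\pi_0\Hom_{\kappa'}(L_{\kappa'},\kappa'[1])\to\pi_0\Hom_A(L_A,\kappa'[1])$$
is surjective. By the naturality of \eqref{eq:cotangent}, the class $y_j$ comes from
$H^2(\kappa')$ under the ring homomorphism $H^\bullet(\kappa')\to H^\bullet(A,\kappa').$
Now
$$H^\bullet(\kappa')\cong\kappa'[e_0,e_1,\dots]/(e_0^p,e_1^p,\dots),\qquad\deg e_i=2p^i.$$
This is proved for $\F_p$ in \cite{FLS}, and it extends to perfect fields by
\cite[Section 2]{KN}. So every class of degree two has vanishing $p$-th power, and the
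claim follows.

{\it Step 3: from residue fields to $A/p.$} Here $M/p$ denotes the cone of multiplication
by $p.$ The homotopy groups of $T(A)/p$ are finitely generated over $P.$ Indeed, $T(A)$ has
a filtration with graded pieces $HH(A/\Z)\otimes_\Z THH_i(\Z)[i],$ and $HH(A/\Z)$ has one
with graded pieces $\bigwedge^iL_A[i].$ The complex $L_A/p$ is perfect, because $P/p$ is
zero or has a finite $p$-basis.

Consider the complex of $P$-modules
$$E=\colim_b\ \Hom_A(T(A),A/p)[2b],$$
with transition maps given by $y_j.$ Let $\fq$ be any prime of $P,$ with residue field
$\kappa.$ We have $\Hom_A(T(A),M/p)\simeq\Hom_A(T(A)/p,M)[1],$ the module $T(A)/p$ is
pseudo-coherent, and $\kappa$ has finite flat dimension over $P.$ Therefore
$$E\otimes_P\kappa\simeq\colim_b\ \Hom_A(T(A),(A/p)\otimes_P\kappa)[2b].$$
The module $(A/p)\otimes_P\kappa$ vanishes unless $\fq$ contains $p$ and all the $f_j.$ In
any case it has a finite filtration by shifts of $\kappa$-vector spaces. So Step 2 gives
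$E\otimes_P\kappa=0$ whenever $g\notin\fq.$

A complex over a noetherian ring vanishes if all its fibres do \cite{Ne}. Thus $E[1/g]=0.$
This means that a power of $gy_j$ kills the image of $1$ in $H^0(A,A/p).$ In other words,
this power is divisible by $p$ in $H^\bullet(A),$ as required.
\end{proof}

\begin{remark}
Let $\kk=\bS,$ $c=1,$ and let $M$ be a module over $A=P/(f).$ Since
$THH(A)=THH(P)\otimes_{THH(\bS[\tau])}\bS,$ the groups $H^\bullet(A,M)$ are computed by
polynomials in $y$ over the Mac Lane cochains of $P,$ with the differential
$b+y\delta_{[f]}$ of \cite{Ef}. Inverting $y$ gives $HML^{II,\bullet}(P,f;M).$ So
Proposition \ref{prop:operators} says that this invariant vanishes where $f$ is
non-critical. For $p$-adic discrete valuation rings the vanishing is proved in
\cite[Section 10]{Ef}. We will not use this translation.
\end{remark}

\subsection{Nilpotence in the centre}
The next statement contains Theorem \ref{th:nilpotence_intro}.

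\begin{theo}\label{th:nilpotence}
Let $R$ be a quotient of $P,$ and $t\in R$ an element such that $R[1/t]$ is regular. Then
$t$ is nilpotent in $\pi_0Z(\Dsg(R)).$
\end{theo}

\begin{proof}
Let $\fp$ be a prime of $R$ with $R_\fp$ regular. It suffices to find an element outside
$\fp$ that vanishes in $\pi_0Z(\Dsg(R)).$

Choose $f_1,\dots,f_c$ in the kernel of $P\to R$ that generate it minimally at $\fp.$ Since
the regular locus is open, we can choose $g\in P$ outside $\fp$ which satisfies the
hypothesis of Proposition \ref{prop:operators}, and such that $A[1/g]\simeq R[1/g].$ Take
$b$ with $g^by_j^b=0$ for all $j,$ and put
$$K=\fib(y_1^b)\otimes_A\dots\otimes_A\fib(y_c^b).$$
The bimodule map $g^b:A\to A$ lifts to each $\fib(y_j^b).$ Hence $g^{bc}:A\to A$ factors
through $K.$ By \eqref{eq:koszul}, $K$ has a finite filtration by shifts of $A\otimes_PA.$

The $R$-bimodule $B=R\otimes_AK\otimes_AR$ thus has a finite filtration by shifts of
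$R\otimes_PR.$ Since $P$ is regular, this has two consequences. First, $B$ is bounded; say
$\pi_iB=0$ for $i>n\geq0.$ Second, $B\otimes_RM$ is perfect for every
$M\in D^b_{coh}(R),$ because $R\otimes_PM$ is.

We have bimodule maps $R\otimes_AR\to B\to R$ whose composition is $g^{bc}$ times the
multiplication map. The first one factors through $\tau_{\leq n}(R\otimes_AR).$ The fibre
of $\tau_{\leq n}(R\otimes_AR)\to R$ has finitely many non-zero homotopy groups. They are
finitely generated over $R$ and vanish after inverting $g.$ So some power $g^e$ acts as
zero on this fibre, as a module over $R\otimes_AR.$ Hence $g^e:R\to R$ lifts to
$\tau_{\leq n}(R\otimes_AR).$

Altogether we obtain bimodule maps $R\to B\to R$ whose composition is $g^{bc+e}.$ So the
endomorphism $g^{bc+e}$ of the identity functor of $D^b_{coh}(R)$ factors through the
functor $B\otimes_R-,$ which takes values in $\Perf(R).$ It therefore induces the zero
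endomorphism of the identity functor of $\Dsg(R).$
\end{proof}

\section{Categories with a nilpotent action}
\label{sec:nilpotent}

\subsection{Trivializing the action}
In this subsection $\Lambda$ is graded by total degree, and $\Free$ denotes the free
$E_2$-algebra on a graded $\kk$-module. The following lemma is due to Lurie \cite{Rot}.

\begin{lemma}\label{lem:cells}
As a graded $E_2$-algebra, $\Lambda$ is the colimit of a sequence
$\kk=\Lambda^{(0)}\to\Lambda^{(1)}\to\cdots,$ where $\Lambda^{(i)}$ is a pushout of
$$\kk\leftarrow\Free(Q_i[-1])\to\Lambda^{(i-1)}.$$
Here $Q_i$ has weight $i$ and is a finite sum of copies of $\kk[2i-2],$ and $\Lambda^{(1)}$
is free on $t_1,\dots,t_d.$
\end{lemma}

\begin{proof}
Inductively, let $Q_i$ be the cone of $\Lambda^{(i-1)}\to\Lambda$ in weight $i.$ Then
$\Lambda^{(i)}\to\Lambda$ is an equivalence in weights at most $i.$ It follows that $Q_i$
is the weight $i$ part of the $E_2$-indecomposables of $\Lambda.$ By \cite{BM}, this is the
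weight $i$ part of the twofold bar construction, shifted by $[-2].$

For $d=1$ the first bar construction is $\kk\oplus\kk[1],$ with $\kk[1]$ in weight one. So
the second one is $\kk[2i]$ in weight $i.$ For general $d$ we take the tensor product.
\end{proof}

\begin{prop}\label{prop:trivial}
Let $\varphi:\Lambda\to Z$ be a map of $E_2$-algebras such that $\varphi(t_i)=0$ in
$\pi_0Z$ for all $i.$ Then the restriction of $\varphi$ to $\kk[t_1^2,\dots,t_d^2]$ is
homotopic, as an $E_2$-map, to the composition of the augmentation with the unit.
\end{prop}

\begin{proof}
Let $G$ be the pushout of $\kk\leftarrow\Lambda^{(1)}\to\Lambda$ in graded $E_2$-algebras.
Forgetting the grading preserves this pushout, so $\varphi$ factors through $G.$ It
suffices to show that any two graded $E_2$-maps $\kk[t_1^2,\dots,t_d^2]\to G$ are
homotopic.

Call a graded module \emph{steep} if its part of weight $j$ is $j$-connective for every
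$j.$ Steep modules are closed under tensor products and colimits. Hence free algebras on
steep modules are steep, and so are colimits of steep algebras.

The algebra $G$ is built from $\kk$ by the cell attachments of Lemma \ref{lem:cells} with
$i\geq2.$ The first of them gives $\Free(Q_2),$ because $\kk$ vanishes in weight two. The
module $Q_2$ is steep. For $i\geq3$ the module $Q_i[-1]$ is steep, since $2i-3\geq i.$
Therefore $G$ is steep.

By Lemma \ref{lem:cells}, the cells of $\kk[t_1^2,\dots,t_d^2]$ have weight $2i$ and
dimension $2i-2.$ The obstruction to extending a homotopy over such a cell lies in
$\pi_{2i-2}$ of the weight $2i$ part of $G.$ This group is zero, so the homotopy can be
constructed cell by cell.
\end{proof}

\begin{cor}\label{cor:pro}
Let $\cC$ be a $\Lambda$-linear category such that the $t_i$ are nilpotent in
$\pi_0Z(\cC).$ Then the functors $\iota_m:\cC\to\cC_m$ form a pro-isomorphism. That is, for
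every category $\cT$ the map
$$\colim_m\Map(\cC_m,\cT)\to\Map(\cC,\cT)$$
is an equivalence.
\end{cor}

\begin{proof}
Suppose that $t_i^a=0$ for all $i,$ and put $s_i=t_i^{2a}.$ By Proposition
\ref{prop:trivial}, the algebra $\kk[s]=\kk[s_1,\dots,s_d]$ acts on $\cC$ through its
augmentation. Hence, naturally in $m,$
$$\cC_{2am}\simeq\cC\otimes_{\kk[s]}\kk[s]/(s^m)\simeq\cC\otimes B_m,\qquad
B_m=\kk\otimes_{\kk[s]}\kk[s]/(s^m).$$
By Lemma \ref{lem:weights} 2), each map $B_{m+1}\to B_m$ factors through the initial
$E_\infty$-algebra $\kk.$ So $\kk\to\{B_m\}$ is a pro-isomorphism of $E_\infty$-algebras.
It remains to apply the functor $\cC\otimes-.$
\end{proof}

\subsection{Recognizing an equivalence}
A functor $\cC_m\to\cC$ inverse to this pro-isomorphism is usually not $\Lambda$-linear. In
the next proposition no functor is assumed to be $\Lambda$-linear. Also, only one of the two
categories is assumed to be a retract of its reduction. This is the reason why $N$ in
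Theorem \ref{th:main} does not depend on $X'.$

\begin{prop}\label{prop:recognition}
Let $\cC$ and $\cD$ be $\Lambda$-linear categories, with reduction functors $\iota_m$ and
$j_m$ respectively. Let $n>m,$ and suppose that we are given identifications
$\cC_n\simeq\cD_n$ and $\cC_m\simeq\cD_m$ compatible with $q_{n,m}.$ Assume the following:

(i) there is a functor $\rho:\cC_m\to\cC$ with $\rho\iota_m\simeq\id;$

(ii) there is a functor $\Phi:\cD\to\cC$ with $\iota_n\Phi\simeq j_n;$

(iii) if $D\in\cD$ and $D\otimes_\Lambda\Lambda_1=0,$ then $D=0.$

Then $\Phi$ is an equivalence.
\end{prop}

\begin{proof}
Applying $q_{n,m}$ to (ii), we get $\iota_m\Phi\simeq j_m.$ Fix $D\in\cD.$ By (i) and
\eqref{eq:hom}, the functor $\Hom_\cC(\Phi(-),\Phi D)$ on $\cD$ is a retract of
$$\Hom_{\cD_m}(j_m(-),j_mD)\simeq\Hom_\cD(-,D\otimes_\Lambda\Lambda_m).$$
Since $\cD$ is idempotent complete, it is represented by an object $\widetilde D\in\cD.$ By
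the Yoneda lemma, the functors
$$\cD\xrightarrow{\ \Phi\ }\cC\xrightarrow{\ \iota_n\ }\cC_n
\xrightarrow{\ q_{n,m}\ }\cC_m\xrightarrow{\ \rho\ }\cC$$
give a sequence of maps
$$D\to\widetilde D\to D\otimes_\Lambda\Lambda_n\to D\otimes_\Lambda\Lambda_m\to\widetilde D.$$
The composition of the last three is an equivalence. The third map, and the composition of
the first two, are the natural ones.

Let $W$ be the cone of $D\to\widetilde D.$ Take the cone of the map from $D$ to each of the
other terms. We see that $\id_W$ factors through the natural map
$$D\otimes_\Lambda J_n[1]\to D\otimes_\Lambda J_m[1].$$
By Lemma \ref{lem:weights} 1), this map becomes null after tensoring with $\Lambda_1.$ So
$W\otimes_\Lambda\Lambda_1=0,$ and $W=0$ by (iii). Thus $\Phi$ is fully faithful.

Finally, $\Phi\simeq\rho j_m.$ The image of $j_m$ generates $\cC_m,$ and $\rho$ is
essentially surjective. So the image of $\Phi$ generates $\cC.$ This image is a thick
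subcategory, hence it is all of $\cC.$
\end{proof}

Condition (iii) holds for $\cD=\Dsg(R,t).$ Indeed, each $t_i$ is nilpotent on each object,
so the cone of $t_i$ on a non-zero object is non-zero.

\section{Derived thickenings}
\label{sec:thickenings}

In this section $R$ is a noetherian $\kk$-algebra, and $t=(t_1,\dots,t_d)$ is a sequence of
its elements. We put $\fa=(t_1,\dots,t_d)$ and
$$R_m=R\otimes_\Lambda\Lambda_m.$$
This $E_\infty$-algebra does not change when $R$ is replaced by its $\fa$-adic completion.

\begin{lemma}\label{lem:reductions}
Let $\cD=\Dsg(R,t).$ The tower $\cD_\ell\to\dots\to\cD_1$ can be constructed from the
$\Lambda_{\ell+1}$-algebra $R_{\ell+1}$ alone. The construction is natural with respect to
flat homomorphisms of rings and to enlarging the sequence $t.$
\end{lemma}

\begin{proof}
The category $\cB=D^b_{coh,V(\fa)}(R)$ is generated by the finitely generated modules over
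$R/\fa=\pi_0R_1.$ Its subcategory $\cP=\Perf_{V(\fa)}(R)$ is generated by the Koszul complex
$R_1,$ see \cite{Ne}. By \eqref{eq:hom}, extension of scalars identifies $\cB_m$ with the
full subcategory of $R_m$-modules generated by the objects $M\otimes_RR_m,$ where $M$ is a
finitely generated $\pi_0R_1$-module. Likewise, $\cP_m$ is generated by $R_1\otimes_RR_m.$
We have $\cD_m=\cB_m/\cP_m.$

For an $R_1$-module $M,$
$$M\otimes_RR_m\simeq M\otimes_{R_1}(R_1\otimes_RR_m).$$
The diagram $R_1\to R_1\otimes_RR_m\leftarrow R_m$ is obtained by applying
$R\otimes_\Lambda-$ to the diagram of Lemma \ref{lem:weights} 3). So it is also obtained by
applying $R_{m+1}\otimes_{\Lambda_{m+1}}-$ to a diagram that does not depend on $R.$ Hence
the subcategories $\cP_m\subset\cB_m$ are determined by $R_{m+1}.$

The transition functors, and the functors induced by flat homomorphisms or by enlarging
$t,$ are restrictions of extension of scalars to these full subcategories. So they and all
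their coherences are determined as well.
\end{proof}

\begin{lemma}\label{lem:jets}
Assume that $R$ is $\fa$-adically complete, and fix $m.$ For all large $N,$ the
$\Lambda_m$-algebra $R_m$ can be constructed functorially from the ring $R/\fa^N$ with its
elements $t_i.$ The lower bound on $N$ depends only on $m,$ the graded ring $\gr_\fa R,$ and
the classes of the $t_i$ in $\fa/\fa^2.$
\end{lemma}

\begin{proof}
We work with filtered $\kk$-modules $F^0M\leftarrow F^1M\leftarrow\cdots.$ Let $L$ be the
functor that replaces $F^iM$ by $F^iM/F^NM$ for $i<N,$ and by zero for $i\geq N.$ It is a
localization. Its kernel consists of the objects with $\gr^i=0$ for $i<N,$ which form a
tensor ideal. So $L$ is a symmetric monoidal localization.

Filter $R$ by the powers of $\fa,$ and filter $\Lambda$ and $\Lambda_m$ by total degree.
Then $R_m$ is a filtered $\Lambda_m$-algebra, and its filtration is complete. Its
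associated graded is the Koszul complex of the classes of $t_1^m,\dots,t_d^m$ on
$\gr_\fa R.$ The homology of this complex is a finitely generated graded module, killed by
a power of the ideal of elements of positive degree. So it vanishes in degrees at least
$N$ when $N$ is large. By completeness we then have $F^iR_m=0$ for $i\geq N,$ and hence
$$R_m\simeq L(R_m)\simeq L\big(L(R)\otimes_\Lambda\Lambda_m\big).$$
Finally, $L(R)$ is the ordinary ring $R/\fa^N,$ filtered by the powers of $\fa.$ Its
$\Lambda$-algebra structure is given by the elements $t_i.$
\end{proof}

The last lemma of this section will give the regularity assertion in Theorem \ref{th:main}.

\begin{lemma}\label{lem:regular}
Assume that $R$ is $\fa$-adically complete, and let $\cD=\Dsg(R,t).$ Suppose that for some
$m$ the functor $j_m:\cD\to\cD_m$ is faithful on homotopy categories. Then $\Spec R$ is
regular outside $V(\fa).$
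\end{lemma}

\begin{proof}
We first check that $-\otimes_\Lambda\Lambda_1$ kills no non-zero object $F$ of $\Dsg(R).$
The object $F\oplus F[1]$ is the image of some $M\in D^b_{coh}(R).$ If $M\otimes_RR_1$ is
perfect, then $M$ is perfect at each maximal ideal, because all maximal ideals contain
$\fa.$ So $M$ is perfect and $F=0.$

For $F\in\Dsg(R),$ let $\varphi_F:F\otimes_\Lambda J_m\to F$ be the natural map. If
$F\in\cD,$ then $j_m(\varphi_F)=0,$ and so $\varphi_F=0.$

Now let $F$ be arbitrary, and take $n>m.$ The object $F\otimes_\Lambda\Lambda_n$ lies in
$\cD.$ By naturality, the composition of $\varphi_F$ with $F\to F\otimes_\Lambda\Lambda_n$
vanishes. Hence $\varphi_F=\varphi_F\beta\alpha,$ where
$\alpha:F\otimes_\Lambda J_m\to F\otimes_\Lambda J_n$ is some map and $\beta$ is induced by
$J_n\to J_m.$ By Lemma \ref{lem:weights} 1) and the first paragraph, $1-\beta\alpha$ is
invertible. So $\varphi_F=0,$ and $F$ is a summand of $F\otimes_\Lambda\Lambda_m\in\cD.$

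Thus every object of $\Dsg(R)$ is killed by a power of $\fa.$ Apply this to $R/\fp,$ where
$\fp\not\supset\fa,$ and localize at $\fp.$ We find that the residue field of $R_\fp$ is
perfect as a complex, so $R_\fp$ is regular.
\end{proof}

\section{Finite determinacy}
\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We take $\kk=\bS$ for the first assertion, and $\kk=k$ for the $k$-linear one.

Choose a finite affine open cover $\{U_\alpha\}$ of $X.$ On each $U_\alpha$ choose a finite
sequence $t_\alpha$ of generators of the ideal of $Y.$ For a non-empty set $I$ of indices,
let $U_I=\Spec R_I$ be the intersection. Let $t_I$ be the union of the sequences
$t_\alpha$ with $\alpha\in I,$ and let $\Lambda_I$ be the polynomial algebra on the
corresponding variables. By Proposition \ref{prop:orlov} 1),
$$\cC_I:=\Dsg(R_I,t_I)=\Dsg(R_I).$$
Write $\cC_{I,m}$ for the reductions of this $\Lambda_I$-linear category. As $I$ varies, we
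get diagrams $\cC_\bullet$ and $\cC_{\bullet,m}$ indexed by a finite poset, and maps of
diagrams $\iota_m:\cC_\bullet\to\cC_{\bullet,m}.$

{\it Step 1: the retraction.} By Theorem \ref{th:nilpotence} and Corollary \ref{cor:pro},
the $\iota_m$ form a pro-isomorphism for each $I.$ Mapping spaces between diagrams over a
finite poset are finite limits of mapping spaces between their terms. Finite limits commute
with filtered colimits. So for every diagram $\cT_\bullet$ we have
$$\colim_m\Map(\cC_{\bullet,m},\cT_\bullet)\simeq\Map(\cC_\bullet,\cT_\bullet).$$

Taking $\cT_\bullet=\cC_\bullet,$ we obtain an integer $m$ and a map
$\rho:\cC_{\bullet,m}\to\cC_\bullet$ with $\rho\iota_m\simeq\id.$ Put $n=m+1,$ and take
$\cT_\bullet=\cC_{\bullet,n}.$ The endomorphisms $\id$ and $\iota_n\rho\,q_{n,m}$ of
$\cC_{\bullet,n}$ agree after composition with $\iota_n.$ Hence there is an $\ell>n$ with
\begin{equation}\label{eq:transition}
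q_{\ell,n}\simeq\iota_n\,\rho\,q_{\ell,m}.
\end{equation}
Choose $N\geq2$ so that Lemma \ref{lem:jets} applies, at level $\ell+1,$ to the completions
of all the rings $R_I.$ None of these choices involves $X'.$

{\it Step 2: comparing the reductions.} Let $(X',Y')$ be $N$-close to $(X,Y),$ and identify
$Y'$ with $Y.$ The open subset $Y\cap U_I$ is affine. So the corresponding open part of the
formal completion of $X'$ along $Y'$ is $\Spf R'_I$ for a noetherian ring $R'_I.$ Let
$\fa_I\subset R_I$ and $\fa'_I\subset R'_I$ be the ideals of $Y$ and $Y'.$ We have
isomorphisms $R_I/\fa_I^N\cong R'_I/\fa_I'^N,$ natural in $I.$

Use them to lift each $t_\alpha$ to a sequence $t'_\alpha$ in $R'_\alpha.$ By Nakayama's
lemma, $t'_I$ generates $\fa'_I.$ The graded rings of $R_I$ and $R'_I$ agree, together with
the classes of $t_I$ and $t'_I.$ So Lemma \ref{lem:jets} applies to $R'_I$ with the same
$N.$ It gives equivalences $R_{I,\ell+1}\simeq R'_{I,\ell+1}$ over $\Lambda_{I,\ell+1},$
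natural in $I.$

Put $\cD_I=\Dsg(R'_I,t'_I),$ with reduction functors $j_i.$ By Lemma \ref{lem:reductions},
we obtain identifications of diagrams
$$\cD_{\bullet,i}\simeq\cC_{\bullet,i},\qquad i\leq\ell,$$
which are compatible with the transition functors.

{\it Step 3: the equivalence.} Define $\Phi=\rho j_m:\cD_\bullet\to\cC_\bullet.$ By
\eqref{eq:transition},
$$\iota_n\Phi\simeq\iota_n\,\rho\,q_{\ell,m}\,j_\ell\simeq q_{\ell,n}\,j_\ell\simeq j_n.$$
So Proposition \ref{prop:recognition} shows that each $\Phi_I$ is an equivalence.

The open subsets $U'_\alpha=X'\setminus(Y'\setminus U_\alpha)$ cover $X'.$ By Proposition
\ref{prop:orlov} 2), we have $\cD_I\simeq\Dsg(U'_I,Y'\cap U'_I),$ naturally in $I.$ Now pass
to $\Ind$-completions, take the limit over $I,$ and then take compact objects. By
Proposition \ref{prop:orlov} 3), we get
$$\Dsg(X',Y')\simeq\Dsg(X,Y)=\Dsg(X).$$

{\it Step 4: regularity of $X'\setminus Y'.$} The functor $j_m\simeq\iota_m\Phi$ is faithful
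on homotopy categories, since $\iota_m$ has a left inverse. By Lemma \ref{lem:regular},
each $\Spec R'_\alpha$ is regular outside $V(\fa'_\alpha).$

Suppose that $x\in X'\setminus Y'$ is a singular point. It specializes to a closed singular
point $z,$ which lies in $Y'$ by assumption; say $z\in U_\alpha.$ The map
$\cO_{X',z}\to(R'_\alpha)_z$ is faithfully flat. Any prime over $x$ lies outside
$V(\fa'_\alpha),$ so its local ring is regular. Regularity descends along flat local maps,
and we get a contradiction.

Hence $X'\setminus Y'$ is regular, and $\Dsg(X',Y')=\Dsg(X').$ The theorem is proved.
\end{proof}

\section{Applications and examples}
\label{sec:applications}

\begin{proof}[Proof of Corollary \ref{cor:dvr}]
Let $Y$ and $Y'$ be the special fibres. By flatness, the graded algebras in Definition
\ref{defi:close} are polynomial algebras on $\pi$ and $\pi'.$ So the pairs are $N$-close.
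Since $X'$ is proper, all its closed points lie in $Y'.$ Now apply Theorem \ref{th:main}.
\end{proof}

The next example shows that Theorem \ref{th:main} cannot be deduced from Orlov's theorem by
extending the given isomorphism to the formal neighbourhoods.

\begin{example}\label{ex:formal}
Let $C$ be a smooth projective complex curve of genus at least two, and let
$R=\C[[t,x,y]]/(xy-t^2).$ Put $X=C\times\Spec R,$ with singular locus $Y=C.$ For any $N$
there is a non-constant deformation of $C$ over $\C[[t]]$ which is constant modulo $t^N.$
Let $X'$ be its base change to $R,$ and let $Y'$ be the closed fibre.

The two pairs are $N$-close, so $\Dsg(X')\simeq\Dsg(X)$ for large $N.$ But the formal
completions are not isomorphic over $\C.$ Both have $R$ as the ring of global functions,
and only the first is a constant family over this ring.
\end{example}

We now take for $Y$ a point. No Gorenstein or Cohen--Macaulay hypothesis is needed.

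\begin{cor}\label{cor:isolated}
Let $(R,\m)$ be a complete noetherian local ring with perfect residue field $k,$ which is
regular outside $\m.$

1) There is an $N$ such that $\Dsg(R')\simeq\Dsg(R)$ as stable $\infty$-categories, for
every noetherian local ring $(R',\m')$ which has the same Hilbert function as $R$ and
satisfies $R'/\m'^N\cong R/\m^N.$

2) Let $k$ have characteristic $p,$ and suppose that $R=\widetilde R/p$ for a complete
noetherian local ring $(\widetilde R,\widetilde\m)$ flat over $W(k).$ If $N$ is large and
$g\in\widetilde\m^N$ is a non-zero-divisor on $R,$ then $R'=\widetilde R/(p-g)$ is flat over
$W(k),$ and $\Dsg(R')\simeq\Dsg(R).$

3) The category $\Dsg(R)$ is equivalent to the singularity category of the local ring at a
closed point of a scheme of finite type over $W(k),$ or over $k$ if $k$ has characteristic
zero.
\end{cor}

\begin{proof}
1) Take $N$ as in Theorem \ref{th:main}, and larger than the degrees of a set of defining
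relations of $\gr_\m R.$ Then the isomorphism of truncations induces a surjection
$\gr_\m R\to\gr_{\m'}R'.$ It is bijective because the Hilbert functions agree. So the pairs
are $N$-close.

2) The sequence $p,g$ is regular on $\widetilde R,$ hence so is $p-g,p.$ This gives
flatness. Clearly $R'/\m'^N\cong R/\m^N.$ By \cite{MQS}, a sufficiently small perturbation
of a regular sequence does not change the Hilbert function of the quotient. So 1) applies.

3) For every $N$ there is such a local ring $R'$ with $R'/\m'^N\cong R/\m^N$ and
$\gr_{\m'}R'\cong\gr_\m R.$ This is the form of Artin approximation proved in \cite{CJ}; see
also \cite[Tag 07XB]{St}. Again 1) applies.
\end{proof}

Every isolated complete intersection singularity over $k$ of positive dimension admits
$\widetilde R$ and $g$ as in 2). So its singularity category is also that of a ring of
characteristic zero.

\begin{proof}[Proof of Theorem \ref{th:not_dg}]
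Put $A_n=\Z_p[[z]]/(pz-z^{n+1})$ and $A_\infty=\Z_p[[z]]/(pz).$ The ring $A_\infty$ is
reduced of dimension one, so it is an isolated singularity. For $n\geq N,$ the rings $A_n$
and $A_\infty$ have the same Hilbert function and agree modulo the $N$-th power of the
maximal ideal. By Corollary \ref{cor:isolated} 1), $\Dsg(A_n)\simeq\Dsg(A_\infty)$ for large
$n.$

On the other hand, $A_n$ is flat over $\Z$ for finite $n,$ and $A_n/p=\F_p[z]/(z^{n+1}).$
Extension and restriction of scalars along $A_n\to A_n/p$ preserve bounded coherent
complexes and perfect complexes. So they induce adjoint functors on singularity categories.
By \eqref{eq:hom}, the functor
$$\Dsg(A_n)\otimes_\Z\F_p\to\Dsg\big(\F_p[z]/(z^{n+1})\big)$$
is therefore fully faithful. It takes $A_n/z=\Z_p$ to the generator $\F_p,$ so it is an
equivalence. The category on the right has exactly $n$ indecomposable objects. Hence the
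$\Z$-linear category $\Dsg(A_n)$ determines $n.$
\end{proof}

\begin{thebibliography}{MQS}

\bibitem[Ar]{Ar} M. Artin, Algebraic approximation of structures over complete local rings.
Publ. Math. IH\'ES 36 (1969).

\bibitem[BM]{BM} M. Basterra, M. A. Mandell, Homology and cohomology of $E_n$ ring spectra.
Math. Z. and arXiv preprint versions; see also \cite[Section 5.2]{HA}.

\bibitem[Bu]{Bu} R. Burklund, Multiplicative structures on Moore spectra. arXiv:2203.14787.

\bibitem[CJ]{CJ} B. Conrad, A. J. de Jong, Approximation of versal deformations. J. Algebra
255 (2002).

\bibitem[CS]{CS} S. D. Cutkosky, H. Srinivasan, An intrinsic criterion for isomorphism of
singularities. Amer. J. Math. 115 (1993).

\bibitem[De]{De} P. Deligne, Les corps locaux de caract\'eristique $p,$ limites de corps
locaux de caract\'eristique $0.$ In: Repr\'esentations des groupes r\'eductifs sur un corps
local, Hermann, 1984.

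\bibitem[DS]{DS} D. Dugger, B. Shipley, Topological equivalences for differential graded
algebras. Adv. Math. 212 (2007).

\bibitem[Ef]{Ef} A. I. Efimov, Mac Lane (co)homology of the second kind and Wieferich
primes. J. Algebra 467 (2016).

\bibitem[El]{El} R. Elkik, Solutions d'\'equations \`a coefficients dans un anneau
hens\'elien. Ann. Sci. \'Ecole Norm. Sup. 6 (1973).

\bibitem[FLS]{FLS} V. Franjou, J. Lannes, L. Schwartz, Autour de la cohomologie de Mac Lane
des corps finis. Invent. Math. 115 (1994).

\bibitem[Gu]{Gu} T. H. Gulliksen, A change of ring theorem with applications to Poincar\'e
series and intersection multiplicity. Math. Scand. 34 (1974).

\bibitem[HA]{HA} J. Lurie, Higher Algebra. 2017.

\bibitem[HJ]{HJ} M. Hochster, J. Jeffries, A Jacobian criterion for nonsingularity in mixed
characteristic. Amer. J. Math. 146 (2024).

\bibitem[HK]{HK} Z. Hua, B. Keller, Cluster categories and rational curves. Geom. Topol. 28
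(2024).

\bibitem[IT]{IT} S. B. Iyengar, R. Takahashi, The Jacobian ideal of a commutative ring and
annihilators of cohomology. J. Algebra 571 (2021).

\bibitem[KN]{KN} A. Krause, T. Nikolaus, B\"okstedt periodicity and quotients of DVRs.
arXiv:1907.03477.

\bibitem[Mar]{Mar} J.-M. Maranda, On $\mathfrak P$-adic integral representations of finite
groups. Canad. J. Math. 5 (1953).

\bibitem[Mat]{Mat} H. Matsumura, Commutative Ring Theory. Cambridge University Press, 1986.

\bibitem[MQS]{MQS} L. Ma, P. H. Quy, I. Smirnov, Filter regular sequence under small
perturbations. Math. Ann. 378 (2020).

\bibitem[Ne]{Ne} A. Neeman, The chromatic tower for $D(R).$ Topology 31 (1992).

\bibitem[Or]{Or} D. Orlov, Formal completions and idempotent completions of triangulated
categories of singularities. Adv. Math. 226 (2011).

\bibitem[PW]{PW} T. Pirashvili, F. Waldhausen, Mac Lane homology and topological Hochschild
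homology. J. Pure Appl. Algebra 82 (1992).

\bibitem[Rot]{Rot} J. Lurie, Rotation invariance in algebraic $K$-theory. Preprint, 2015.

\bibitem[Sa]{Sa} T. Saito, Frobenius--Witt differentials and regularity. Algebra Number
Theory 16 (2022).

\bibitem[St]{St} The Stacks Project.

\bibitem[To]{To} J.-C. Tougeron, Id\'eaux de fonctions diff\'erentiables. I. Ann. Inst.
Fourier 18 (1968).

\bibitem[TT]{TT} R. W. Thomason, T. Trobaugh, Higher algebraic $K$-theory of schemes and of
derived categories. In: The Grothendieck Festschrift III, Birkh\"auser, 1990.

\end{thebibliography}

\end{document}
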